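\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Singularities of the mass-critical Hartree equation]{Structure of finite-time singularities of the mass-critical Hartree equation at arbitrary mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
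We study finite-time blowup of $H^1$ solutions to
\[
iu_t+\Delta u=-\bigl(|x|^{-2}*|u|^2\bigr)u,\qquad x\in\R^d,\quad d\geq3,
\]
with no assumption on mass, symmetry or decay. We prove that the solution converges in $L^2$ away from finitely many points, and that all the remaining mass lies within $O(\sqrt{T-t})$ of them. At this scale each singularity consists of finitely many point masses, none lighter than the ground state, and no mass lies outside their convex hull. Up to $d+1$ ground-state masses there is nothing but the point masses. Away from collisions they then obey the inverse-square $N$-body law, up to a possible repulsive central force. The main tool is a scale-invariant bound on second time differences of $|u|^2$ which involves only the mass and the energy.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper is about finite-energy solutions of the focusing mass-critical Hartree equation
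\begin{equation*}\tag{Hartree}\label{H}
 iu_t+\Delta u=-\bigl(|x|^{-2}*|u|^2\bigr)u,\qquad (t,x)\in\R\times\R^d,\quad d\geq3.
\end{equation*}
A \emph{solution} on an interval $I$ will always belong to $C(I;H^1(\R^d))$. Data in $H^1$ generate a unique maximal solution \cite{Caz}, along which
\[
 M(u)=\int|u|^2\,dx,\qquad
 E(u)=\frac12\int|\nabla u|^2\,dx-\frac14\iint\frac{|u(x)|^2|u(y)|^2}{|x-y|^2}\,dx\,dy
\]
are constant. If the forward lifespan $[0,T)$ is bounded, then $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to T$, and we say that $u$ blows up at time $T$. The rescaled function $r^{d/2}u(r^2t,rx)$ is again a solution, with mass $M(u)$ and energy $r^2E(u)$.

Let $Q$ be a ground state of $-\Delta Q+Q=(|x|^{-2}*Q^2)Q$. The only fact about $Q$ that we need is the sharp inequality \cite{MXZ1,MXZ2}
\begin{equation}\label{GN}
 \iint\frac{|f(x)|^2|f(y)|^2}{|x-y|^2}\,dx\,dy\leq\frac{2M(f)}{M(Q)}\|\nabla f\|_{L^2}^2 .
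\end{equation}

Up to the mass $M(Q)$ the dynamics is well understood. Solutions of smaller mass scatter, by Miao, Xu and Zhao \cite{MXZ2} for radial data and by Ma, Miao, Rosenzweig and Zheng \cite{MMRZ} in general. At mass $M(Q)$, finite-time blowup in $H^1$ was classified in \cite{MXZ1}. Ma, Miao and Zheng \cite{MMZ} recently classified all non-scattering $L^2$ solutions of that mass: they are solitary waves or their pseudo-conformal images. For the uniqueness and nondegeneracy of $Q$ assumed there, see Gu and Yang \cite{GY}.

Above $M(Q)$, the literature on the shape of singularities consists of examples in dimension four. Krieger, Lenzmann and Rapha\"el \cite{KLR} perturbed the pseudo-conformal solution. G\'omez, Schmid and Wu \cite{GSW} and Schmid and Wu \cite{SW} constructed solutions in which any number of ground states collide at time $T$, from mutual distances of order $\sqrt{T-t}$, along orbits of the $N$-body problem with potential $|x|^{-2}$.

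More is known for the local equation $iu_t+\Delta u=-|u|^{4/d}u$. Merle and Rapha\"el \cite{MR} conjectured that a blowup solution concentrates at finitely many points and converges in $L^2$ elsewhere, and Zhang \cite{Zhang} has just proved this. His theorem does not describe the concentration at any shrinking scale. Kwak and Kwon \cite{KK} excluded the self-similar rate and showed, for radial solutions, that the concentrating mass lies within $o(\sqrt{T-t})$ of the origin. By \cite{GSW,SW}, the last statement fails for non-radial solutions of \eqref{H}, because the attraction between bubbles is of leading order at distance $\sqrt{T-t}$. This raises the question of what a general singularity of \eqref{H} looks like, and of how far it resembles a collision of particles.

\subsection{Main results}

Our first theorem locates the singularity and determines its size.

\begin{theorem}[Mass decomposition]\label{main1}
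Let $u$ be a solution of \eqref{H} which blows up at time $T<\infty$. There are $u^*\in L^2(\R^d)$, a nonempty finite set $S\subset\R^d$ and numbers $m(x_0)\geq M(Q)$, $x_0\in S$, such that the following hold as $t\to T$.
\begin{enumerate}
\item Against bounded continuous functions,
\[
 |u(t)|^2dx\longrightarrow|u^*|^2dx+\sum_{x_0\in S}m(x_0)\delta_{x_0}.
\]
\item For all $A\geq2$, with $C=C(d,M(u))$,
\[
 \limsup_{t\to T}\int_{\dist(x,S)\geq A\sqrt{T-t}}|u(t)-u^*|^2\,dx\leq C\,\frac{\log A}{A^2}.
\]
\item $(T-t)\|\nabla u(t)\|_{L^2}^2\to\infty$.
\end{enumerate}
\end{theorem}

The second theorem describes what is seen at the scale $\sqrt{T-t}$. Fix $x_0\in S$, write $m=m(x_0)$, and put
\begin{equation}\label{rescaled}
 \mu^r_t=r^d|u(T+r^2t,x_0+rx)|^2\,dx,\qquad t<0.
\end{equation}

\begin{theorem}[Structure at the parabolic scale]\label{main2}
Every sequence $r_n\to0$ has a subsequence along which $\mu_t^{r_n}$ converges vaguely, locally uniformly in $t<0$, to measures $\mu_t$ of total mass $m$. Every such limit has the following properties.
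\begin{enumerate}
\item For each $t<0$,
\[
 \mu_t=\sum_{j=1}^{N(t)}m_j(t)\delta_{y_j(t)}+|v(t)|^2dx,\qquad N(t)\geq1,\quad m_j(t)\geq M(Q),
\]
where the $y_j(t)$ are distinct and $v(t)\in L^2$ vanishes outside their convex hull. If $m\leq(d+1)M(Q)$, then $v\equiv0$.
\item Suppose $v\equiv0$. On each component of an open dense set of times, $N$ and the $m_j$ are constant, the $y_j$ are continuous, and
\begin{equation}\label{newton}
 m_j\ddot y_j=\sum_{k\neq j}\Bigl(-\frac{4m_jm_k}{|y_j-y_k|^4}+\sigma_{jk}\Bigr)(y_j-y_k)
\end{equation}
for some nonnegative Radon measures $\sigma_{jk}=\sigma_{kj}$ in the time variable.
\item If $m<2M(Q)$, then $\mu_t\equiv m\delta_0$. Hence, for every $\eps>0$,
\[
 \lim_{t\to T}\int_{|x-x_0|<\eps\sqrt{T-t}}|u(t)|^2\,dx=m.
\]
\end{enumerate}
\end{theorem}

When $\sigma_{jk}=0$, \eqref{newton} is the classical $N$-body problem, so Theorem~\ref{main2} is a partial converse to the constructions of \cite{GSW,SW}. For $d=4$ those constructions show that the scale $\sqrt{T-t}$ in Theorem~\ref{main1} and the constant $2M(Q)$ in Theorem~\ref{main2} are optimal.

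Both theorems rest on an estimate which holds for every solution, however large its gradient.

\begin{theorem}[Time regularity of the density]\label{main3}
For each $M>0$ there are $C_1,C_2>0$, depending only on $d$ and $M$, with the following property. If $u$ solves \eqref{H} on $[t-h,t+h]$ and $M(u)\leq M$, then
\[
 \Bigl|\int\psi\bigl(|u(t+h)|^2-2|u(t)|^2+|u(t-h)|^2\bigr)dx\Bigr|\leq C_1h+C_2E(u)h^2
\]
for every bounded $\psi\in C^2(\R^d)$ with $\|\nabla^2\psi\|_{L^\infty}\leq1$.
\end{theorem}

The case $\psi=0$ already shows that solutions of negative energy have bounded lifespan; for the local equation this is a theorem of Liu \cite{Liu}. The pseudo-conformal symmetry turns Theorem~\ref{main1} into a statement about global solutions.

\begin{corollary}\label{global}
Let $u$ solve \eqref{H} on $[0,\infty)$, with $xu(0)\in L^2$. There are $u_+\in L^2$, a finite and possibly empty set $S$ of velocities, and $m(\xi)\geq M(Q)$ for $\xi\in S$, such that $M(u)=M(u_+)+\sum_{\xi\in S}m(\xi)$ and
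\[
 \lim_{A\to\infty}\limsup_{t\to\infty}\Bigl(\int_{\dist(x,tS)\geq A\sqrt t}|u(t)-e^{it\Delta}u_+|^2
 +\sum_{\xi\in S}\Bigl|m(\xi)-\int_{|x-t\xi|<A\sqrt t}|u(t)|^2\Bigr|\Bigr)=0.
\]
\end{corollary}

\begin{remark}
We do not prove that $v=0$ when $m>(d+1)M(Q)$, nor that $\sigma_{jk}=0$. The measures $\sigma_{jk}$ come from kinetic energy of vanishing mass located between the bodies, and we know no example in which they are nonzero. We also make no claim that the masses are multiples of $M(Q)$.
\end{remark}

\subsection{Outline of the proof}

\subsubsection*{Almost convexity.}
Let $a$ be convex, affine near the places where $u$ is concentrated, and close to $|x|^2$ elsewhere. As long as the concentration stays where $a$ is affine, $\int a|u|^2$ is convex in time up to a Lipschitz error. The Hessian of $a$ degenerates anisotropically, so the nonlinear term has to be estimated after integration in time. For this we use the polynomially degenerate weights and local Strichartz estimates of Liu \cite{Liu} and Zhang \cite{Zhang}.

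\subsubsection*{A maximum principle.}
Bubbles move, merge and split, so no single weight works for long. Zhang selects an extremal set of points at the blowup time. We need a bound at all times and scales, and we take instead the supremum over a family of weights with different centers and radii. The family is penalized so that any nearly optimal weight is affine near all the bubbles. A maximum principle in time then proves Theorem~\ref{main3}. This step is modeled on the convex functions of Graf \cite{Graf} in $N$-body scattering and on the cluster argument in von Zeipel's theorem \cite{McG}. It leads to a scale-invariant bound on the kinetic energy away from concentrations of mass at least $M(Q)$.

\subsubsection*{Unique continuation and the equation of motion.}
That bound lets us pass to the limit in \eqref{rescaled}. Away from the heavy atoms, $v$ solves a Schr\"odinger equation. In conformal coordinates $v$ vanishes at both ends of the time interval, and a lemma of Kenig, Ponce and Vega \cite{KPV} shows that it has bounded support. A Carleman estimate shrinks the support to the convex hull of the atoms. Finally, the limit of the momentum equation contains a nonnegative stress of finite mass at infinity. Testing it against monotone vector fields, a duality that also appears in \cite{CW}, gives \eqref{newton}.

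\subsection{Organization of the paper}
Section~\ref{s2} collects notation and tools. Section~\ref{s3} treats the localized variance, Section~\ref{s4} proves Theorem~\ref{main3}, and Section~\ref{s5} bounds the kinetic energy. Sections~\ref{s6} and~\ref{s7} analyze the parabolic limits. The remaining proofs are in Section~\ref{s8}.

\section{Notation and useful lemmas}\label{s2}

\subsection{Notation}
All solutions have mass at most $M$. Constants may depend on $d$ and $M$, and further dependence is indicated. We write
\[
 M_*=M(Q),\qquad K(x)=|x|^{-2},\qquad \rho_t=|u(t)|^2,\qquad V=K*\rho_t,\qquad E_+=\max(E(u),0),
\]
and we also regard $\rho_t$ as a measure. Balls $B(x,r)$ are open. We fix a smooth radial $\chi$ with $0\leq\chi\leq1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Let $2^*=\frac{2d}{d-2}$, and let
\[
 \cX=L^2_tL_x^{2^*,2},\qquad \cX'=L^2_tL_x^{(2^*)',2}
\]
be the endpoint Strichartz space and its dual, in the Lorentz scale.

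\subsection{Some analysis tools}
For finite measures $\nu\geq0$, the H\"older and Sobolev inequalities in Lorentz spaces give
\begin{gather}
 \|K*\nu\|_{L^{d/2,\infty}}\lesssim\nu(\R^d),\qquad
 \|Wf\|_{L^{(2^*)',2}}\lesssim\|W\|_{L^{d/2,\infty}}\|f\|_{L^{2^*,2}},\label{lor1}\\
 \|K*|f|^2\|_{L^\infty}\lesssim\|f\|_{L^{2^*,2}}^2\lesssim\|\nabla f\|_{L^2}^2.\label{lor2}
\end{gather}
The endpoint Strichartz estimate \cite{KT} says that, on any interval containing $t_0$,
\begin{equation}\label{str}
 \|w\|_{\cX\cap L^\infty_tL^2_x}\lesssim\|w(t_0)\|_{L^2}+\|(i\partial_t+\Delta)w\|_{\cX'+L^1_tL^2_x}.
\end{equation}

For a vector field $X$ with bounded derivatives of orders one to three, set
\begin{align*}
 \cQ_X(u)={}&4\Re\int\partial_jX_k\,\partial_ju\,\partial_k\bar u\,dx-\int\Delta(\operatorname{div}X)|u|^2\,dx\\
 &-2\iint\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^4}|u(x)|^2|u(x')|^2\,dx\,dx'.
\end{align*}
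We write $\cQ_a$ for $\cQ_{\nabla a}$. Note that $\cQ_{|x|^2}(u)=16E(u)$. If $a\in C^4$ and $X\in C^3$ are bounded together with their derivatives, solutions satisfy the usual identities
\begin{equation}\label{vir}
 \frac d{dt}\int a\rho_t=2\Im\int\bar u\,\nabla a\cdot\nabla u,\qquad
 \frac d{dt}\,2\Im\int\bar u\,X\cdot\nabla u=\cQ_X(u).
\end{equation}

\begin{lemma}\label{small}
Let $\nu\geq0$ have mass at most $M$, and suppose $\nu(B(x,1))\leq\eta$ for all $x\in F$. Then $\|(K*\nu-4M)_+\|_{L^{d/2,\infty}(F)}\lesssim\eta^{1-2/d}$.
\end{lemma}

\begin{proof}
Tile $\R^d$ by cubes $q$ of diameter $\frac12$, and let $q^*$ be the open $\frac12$-neighborhood of $q$. On $q$ we have $K*\nu\leq K*(\nu|_{q^*})+4M$, and $\nu(q^*)\leq\eta$ if $q$ meets $F$. By \eqref{lor1},
\[
 |\{x\in F:K*\nu-4M>\lambda\}|\lesssim\lambda^{-d/2}\sum_{q\cap F\neq\emptyset}\nu(q^*)^{d/2}\lesssim\lambda^{-d/2}\eta^{d/2-1}.\qedhere
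\]
\end{proof}

\begin{lemma}[Local Strichartz estimate]\label{locstr}
There is $\eta_0=\eta_0(d,M)>0$ with the following property. Let $u$ be a solution on an interval $J$ with $|J|\leq2$. Let $\zeta:\R^d\to[0,1]$ be smooth with bounded derivatives, and suppose $\rho_t(B(x,1))\leq\eta_0$ for $x\in\supp\zeta$ and $t\in J$. Then
\[
 \|\zeta u\|_{\cX(J)}^2\lesssim1+\|[\Delta,\zeta]u\|_{L^1_tL^2_x(J)}.
\]
\end{lemma}

\begin{proof}
We may assume that $J$ is compact, so that all norms are finite. The function $w=\zeta u$ satisfies $(i\partial_t+\Delta)w=-Vw+[\Delta,\zeta]u$. Split $J$ into at most $1+\|[\Delta,\zeta]u\|_{L^1_tL^2_x}$ intervals on which the commutator has $L^1_tL^2_x$ norm at most $1$. Write $V=\min(V,4M)+(V-4M)_+$. On each of these intervals, \eqref{str}, \eqref{lor1} and Lemma~\ref{small} give $\|w\|_\cX\lesssim1+\eta_0^{1-2/d}\|w\|_\cX$. For small $\eta_0$ we get $\|w\|_\cX\lesssim1$. Now square and sum.
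\end{proof}

\begin{lemma}[\cite{KPV}; see also {\cite[Lemma 2.1]{EKPV}}]\label{kpv}
There are $\eps_d,C_d>0$ with the following property. Let $z\in C([0,1];L^2(\R^d))$ solve $(i\partial_t+\Delta)z=Wz+H$, where $\|W\|_{L^1_tL^\infty_x}\leq\eps_d$ and $H\in L^1_tL^2_x$. Then for every $\gamma\in\R$,
\[
 \sup_t\|e^{\gamma x_1}z(t)\|_{L^2}\leq C_d\bigl(\|e^{\gamma x_1}z(0)\|_{L^2}+\|e^{\gamma x_1}z(1)\|_{L^2}+\|e^{\gamma x_1}H\|_{L^1_tL^2_x}\bigr).
\]
\end{lemma}

\section{Almost convexity of the localized variance}\label{s3}

\begin{lemma}\label{convex}
Let $F\subset\R^d$ be closed and $s(x)=\min(1,\dist(x,F))$, with $s\equiv1$ if $F=\emptyset$. Let $a\in C^4$ satisfy
\begin{equation}\label{hess}
 A^{-1}s^8\,\mathrm{Id}\leq\nabla^2a\leq As^7\,\mathrm{Id},\qquad|\nabla^3a|+|\nabla^4a|\leq A.
\end{equation}
Let $u$ be a solution on a compact interval $J$ with $|J|\leq2$, and suppose $\rho_t(B(x,1))\leq\eta_0$ for $x\notin F$ and $t\in J$. Then
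\[
 \int_J\cQ_a(u)\,dt\geq A^{-1}\int_J\int s^8|\nabla u|^2\,dx\,dt-C(A).
\]
\end{lemma}

\begin{proof}
Since $s$ is $1$-Lipschitz and at most $1$,
\[
 |(\nabla a(x)-\nabla a(x'))\cdot(x-x')|\lesssim_A s(x)^7|x-x'|^2+|x-x'|^4 .
\]
Therefore
\begin{equation}\label{Qlow}
 \cQ_a(u)\geq4A^{-1}\|s^4\nabla u\|_{L^2}^2-C(A)\Bigl(1+\int s^7V|u|^2\,dx\Bigr).
\end{equation}
For $n\geq0$ choose a smooth $0\leq\zeta_n\leq1$, equal to $1$ on $\{s>2^{-n-1}\}$ and supported in $\{s>2^{-n-2}\}$, with $|\nabla^k\zeta_n|\lesssim_k2^{kn}$. Then
\[
 s^7\leq\sum_n2^{-7n}\zeta_n^2,\qquad
 \|[\Delta,\zeta_n]u\|_{L^2}\lesssim2^{5n}\|s^4\nabla u\|_{L^2}+2^{2n}.
\]
By \eqref{lor2} and Lemma~\ref{locstr},
\[
 \int_J\int s^7V|u|^2\,dx\,dt\lesssim\sum_n2^{-7n}\|\zeta_nu\|_{\cX(J)}^2\lesssim1+\int_J\|s^4\nabla u\|_{L^2}\,dt.
\]
The right side is linear in $\|s^4\nabla u\|_{L^2}$, so Young's inequality absorbs it in \eqref{Qlow}.
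\end{proof}

We now build the weights. Fix a nondecreasing $g\in C^7([0,\infty))$ with $g=0$ on $[0,1]$, $g(r)=(r-1)^8$ on $[1,\frac32]$ and $g=1$ on $[2,\infty)$. Put
\[
 \beta(x)=\int_{|x|}^\infty2r(1-g(r))\,dr,\qquad\beta_0=\beta(0)\in[1,4].
\]
Then $\beta$ is radially nonincreasing, vanishes for $|x|\geq2$, and equals $\beta_0-|x|^2$ for $|x|\leq1$. Moreover
\begin{equation}\label{hessb}
 \nabla^2(|x|^2+\beta)=2g(|x|)\,\mathrm{Id}+2|x|^{-1}g'(|x|)\,x\otimes x.
\end{equation}

A \emph{configuration} is a pair $(Y,R)$, where $R\geq10$ and $Y$ is a finite, possibly empty, set of points at mutual distances greater than $10R$. It \emph{covers} a measure $\nu$ if $\nu(B(x,1))\leq\eta_0$ whenever $\dist(x,Y)>R$. We set
\[
 b_{Y,R}(x)=\sum_{y\in Y}R^2\beta\Bigl(\frac{x-y}R\Bigr).
\]

Let $\psi$ be bounded and smooth, with $|\nabla^k\psi|\lesssim1$ for $k=2,3,4$, and let $T_y\psi$ be its first-order Taylor polynomial at $y$. Define
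\[
 \psi_{Y,R}=\psi-\sum_{y\in Y}\chi\Bigl(\frac{x-y}{2R}\Bigr)(\psi-T_y\psi).
\]
This function is affine on each $B(y,2R)$. Its derivatives of orders $2,3,4$ are $O(1)$, and $|\psi_{Y,R}-\psi|\lesssim R^2$. By \eqref{hessb}, for $0\leq\eps\leq\eps_0(d)$ the weight
\begin{equation}\label{weight}
 a=|x|^2+b_{Y,R}+\eps\psi_{Y,R}
\end{equation}
satisfies \eqref{hess} with $F=\{\dist(x,Y)\leq R\}$ and $A=A(R)$. Thus Lemma~\ref{convex} applies to it as long as $(Y,R)$ covers $\rho_t$.

\begin{lemma}[Merging]\label{merge}
Let $Z$ have at most $k+1$ points, and let $R_0\geq10$ and $\Lambda\geq2$. There is a configuration $(Y,R)$ with $Y\subset Z$ and $R=R_0\Lambda^i$, $0\leq i\leq k$, such that each point of $Z$ is within $20R/\Lambda$ of $Y$.
\end{lemma}

\begin{proof}
Start from $(Z,R_0)$. If two points of the current set are within ten times the current radius of each other, delete one of them and multiply the radius by $\Lambda$. This stops after $i\leq k$ steps, and each point of $Z$ is then within $10R_0(1+\dots+\Lambda^{i-1})\leq20R/\Lambda$ of a remaining point.
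\end{proof}

\section{Time regularity of the density}\label{s4}

\begin{proof}[Proof of Theorem~\ref{main3}]
By scaling we may take $t=0$ and $h=1$. Convolving $\psi$ with an even mollifier at unit scale changes it by $O(1)$. Hence we may assume $|\nabla^k\psi|\lesssim1$ for $k=2,3,4$.

\medskip\noindent\textbf{Step 1: a penalized family of weights.}
Let $\eta=\eta_0/25$, and choose $\Lambda\geq22$ with $M(22/\Lambda)^2\leq\eta$. Let $\mathcal C$ be the set of triples $c=(k,Y,R)$ such that $(Y,R)$ is a configuration and
\[
 0\leq k\leq M/\eta+2,\qquad\#Y\leq k,\qquad R=10\Lambda^n\ \text{ with }\ k^2\leq n\leq k^2+k,
\]
where $k$ and $n$ are integers. The radii are bounded in terms of $d$ and $M$. For $\nu\geq0$ of mass at most $M$, define
\[
 p_c(\nu)=\int\bigl(b_{Y,R}+\eps(\psi_{Y,R}-\psi)\bigr)d\nu-k\eta\beta_0R^2,\qquad
 \Gamma(\nu)=\sup_{c\in\mathcal C}p_c(\nu).
\]
The choice $k=0$ gives $p_c=0$, so $0\leq\Gamma\leq C$. Let
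\[
 m_{Y,R}=\frac1{\beta_0R^2}\int b_{Y,R}\,d\nu\in[0,M].
\]
We fix $\eps=\eps(d,M)\leq\eps_0$ so small that
\begin{equation}\label{profit}
 p_c(\nu)=\beta_0R^2(m_{Y,R}-k\eta+\theta_c),\qquad|\theta_c|\leq\eta/2.
\end{equation}

\medskip\noindent\textbf{Step 2: nearly optimal weights cover.}
We claim that
\begin{equation}\label{claim}
 p_c(\nu)\geq\Gamma(\nu)-\eta\quad\Longrightarrow\quad(Y,R)\text{ covers }\nu.
\end{equation}
Since $p_c\geq-\eta$ and $R\geq10$, \eqref{profit} gives $m_{Y,R}\geq(k-1)\eta$. In particular $k+1\leq M/\eta+2$.

Suppose that $\nu(B(z,1))>\eta_0$ for some $z$ with $\dist(z,Y)>R$. Let
\[
 W=B(z,1)\cup\bigcup_{y\in Y}B(y,2R).
\]
The function $b_{Y,R}/(\beta_0R^2)$ is at most $\mathbf 1_W$. On $B(z,1)$, which is at distance at least $0.9R$ from $Y$, it is at most $\frac45$. Hence $\nu(W)\geq m_{Y,R}+5\eta$.

Apply Lemma~\ref{merge} to $Y\cup\{z\}$ with $R_0=10\Lambda^{(k+1)^2}$. We obtain $c'=(k+1,Y',R')\in\mathcal C$ with $R'\geq\Lambda R$, such that every point of $W$ is within $22R'/\Lambda$ of $Y'$. Consequently
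\[
 m_{Y',R'}\geq\bigl(1-(22/\Lambda)^2\bigr)\nu(W)\geq m_{Y,R}+4\eta\geq(k+3)\eta.
\]
By \eqref{profit}, $p_{c'}\geq\beta_0\Lambda^2R^2\eta$, while $p_c\leq\beta_0R^2(M+\eta)$. Our choice of $\Lambda$ gives $\Lambda^2\eta\geq242(M+\eta)$. So $p_{c'}>p_c+\eta$, a contradiction which proves \eqref{claim}.

\medskip\noindent\textbf{Step 3: the maximum principle.}
For $|t|\leq1$ let
\[
 I_c(t)=8E(u)t^2+\eps\int\psi\rho_t+p_c(\rho_t),\qquad G(t)=\sup_{c\in\mathcal C}I_c(t).
\]
The function $G$ is continuous, because $t\mapsto\rho_t$ is continuous in $L^1$ and the weights are uniformly bounded. By \eqref{vir}, $I_c''=\cQ_a(u)$ with $a$ as in \eqref{weight}. So \eqref{claim} and Lemma~\ref{convex} give a constant $C_0$, independent of $c$, such that
\begin{equation}\label{slope}
 G-I_c\leq\eta\ \text{ on }[t_1,t_2]\quad\Longrightarrow\quad I_c'(t_2)-I_c'(t_1)\geq-C_0.
\end{equation}

Let $L$ be the affine function which agrees with $G$ at $\pm1$, and put
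\[
 D=C_0^2/\eta,\qquad f=G-L+Dt^2,\qquad f_c=I_c-L+Dt^2\leq f.
\]
We claim that $\max f\leq D+\eta$. Suppose not. Let $t_0$ be a maximum point of $f$, and choose $c$ with $f_c(t_0)\geq\max f-\eta/2$. The two directions of time play the same role, so assume $f_c'(t_0)\geq0$. As long as $f-f_c\leq\eta$ on $[t_0,t]$, \eqref{slope} gives
\[
 f_c(t)\geq f_c(t_0)-C_0(t-t_0)+D(t-t_0)^2\geq f_c(t_0)-\frac{C_0^2}{4D}\geq\max f-\frac{3\eta}4.
\]
In particular $f(t)-f_c(t)\leq3\eta/4$. By continuity, the estimate therefore persists up to $t=1$. Then
\[
 D=f(1)\geq f_c(1)\geq\max f-3\eta/4>D,
\]
which is absurd.

Thus $f(0)\leq D+\eta$, that is, $G(1)-2G(0)+G(-1)\geq-C$. Since $0\leq\Gamma\leq C$, we conclude that
\[
 16E(u)+\eps\int\psi(\rho_1-2\rho_0+\rho_{-1})\geq-C.
\]
The same holds for $-\psi$, and the theorem follows.
\end{proof}

\begin{corollary}\label{modulus}
Let $u$ be a solution on an interval containing $t$ and $t+2^kh$, where $h\in\R$ and $k\geq0$ is an integer. For bounded $\psi\in C^2$,
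\[
 \Bigl|\int\psi(\rho_{t+h}-\rho_t)\Bigr|\lesssim\|\nabla^2\psi\|_{L^\infty}\bigl(k|h|+2^kh^2E_+\bigr)+2^{-k}\|\psi\|_{L^\infty}.
\]
\end{corollary}

\begin{proof}
Let $\delta(h)=\int\psi(\rho_{t+h}-\rho_t)$. Theorem~\ref{main3} gives
\[
 |\delta(h)-\tfrac12\delta(2h)|\lesssim\|\nabla^2\psi\|_{L^\infty}(|h|+h^2E_+).
\]
Iterate $k$ times and use $|\delta(2^kh)|\leq2M\|\psi\|_{L^\infty}$.
\end{proof}

\begin{corollary}\label{terminal}
If $u$ is a solution on $[0,T)$ with $T<\infty$, then $\rho_t$ converges as $t\to T$, against bounded continuous functions, to a measure $\rho_T$. Corollary~\ref{modulus} remains valid for $t=T$ and $h<0$.
\end{corollary}

\begin{proof}
Corollary~\ref{modulus} with $h<0$ shows that $\int\psi\rho_t$ is Cauchy as $t\to T$ for each $\psi\in C_c^\infty$. For $\psi=1-\chi(\cdot/R)$, Theorem~\ref{main3} at the times $0,t/2,t$ gives
\[
 \int\psi\rho_t\leq2\int\psi\rho_{t/2}+C(u)R^{-2}.
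\]
Since $u([0,T/2])$ is compact in $L^2$, the measures $\rho_t$ are tight. The last assertion follows by letting $t\to T$.
\end{proof}

\section{Kinetic energy away from the bubbles}\label{s5}

\begin{proposition}\label{kinetic}
There is $L=L(d,M)$ and, for each $\delta\in(0,M_*)$, there are $c(\delta),C(\delta)>0$, with the following property. Let $u$ be a solution on $[t_0-\ell^2,t_0+\ell^2]$ with $\ell^2E(u)\leq1$, and let
\[
 \Omega=\{x\in\R^d:\rho_{t_0}(B(x,L\ell))<M_*-\delta\}.
\]
Then
\[
 \int_{|t-t_0|\leq c(\delta)\ell^2}\int_\Omega|\nabla u|^2\,dx\,dt\leq C(\delta).
\]
\end{proposition}

\begin{proof}
By scaling, take $t_0=0$ and $\ell=1$. Among the points $z$ with $\rho_0(B(z,2))\geq\eta_0/2$, choose a maximal set $Z$ with mutual distances at least $4$. It has at most $2M/\eta_0$ elements. Lemma~\ref{merge}, with $R_0=10$ and $\Lambda=100$, gives a configuration $(Y,R)$ with $R\lesssim1$ and with $Z$ within $R/5$ of $Y$. If $\dist(x,Y)>R$, then $\dist(x,Z)>4$, and so $\rho_0(B(x,2))<\eta_0/2$. By Corollary~\ref{modulus} there is $c=c(\delta)\leq\frac14$ such that, for $|t|\leq4c$, the configuration covers $\rho_t$ and
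\begin{equation}\label{persist}
 \rho_t(B(y,4R))\leq\rho_0(B(y,5R))+\delta/2,\qquad y\in Y.
\end{equation}

Let $a=|x|^2+b_{Y,R}$ and $I(t)=8E(u)t^2+\int b_{Y,R}\,\rho_t$. Then
\[
 \int_0^{4c}\int_{-\tau}^\tau\cQ_a(u)\,dt\,d\tau=I(4c)-2I(0)+I(-4c)\leq C.
\]
Lemma~\ref{convex}, applied on each $[-\tau,\tau]$, yields
\begin{equation}\label{outside}
 \int_{-2c}^{2c}\int_{\dist(x,Y)\geq R+1}|\nabla u|^2\,dx\,dt\leq C(\delta).
\end{equation}

Choose $L$ at least seven times the largest possible value of $R$. If $y\in Y$ and $B(y,R+1)$ meets $\Omega$, then $\rho_0(B(y,5R))<M_*-\delta$. It remains to bound the kinetic energy in such a ball. Translate so that $y=0$, and put
\[
 \chi_R=\chi(\cdot/2R),\qquad\phi=\chi_R|x|^2,\qquad
 \mathcal N(t)=\int_{R+1\leq|x|\leq5R}|\nabla u|^2\,dx.
\]
By \eqref{outside}, $\int_{-2c}^{2c}\mathcal N\,dt\leq C(\delta)$. We claim that
\begin{equation}\label{local}
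 |\cQ_\phi(u)-16E(\chi_Ru)|\lesssim1+\mathcal N.
\end{equation}
The kinetic terms differ only on $\{2R\leq|x|\leq4R\}$. The kernels of the quartic terms differ by $O(|x-x'|^{-2})$. When $|x-x'|\leq1$ they agree unless $2R-1\leq|x|\leq4R+1$. For such $x$, \eqref{lor2} applied to $\chi(\cdot-x)u$ gives
\[
 \int_{|x-x'|\leq1}\frac{|u(x')|^2}{|x-x'|^2}\,dx'\lesssim1+\mathcal N.
\]
This proves \eqref{local}. By \eqref{GN} and \eqref{persist}, $16E(\chi_Ru)\geq4\delta M_*^{-1}\|\nabla(\chi_Ru)\|_{L^2}^2$. Also $\cQ_\phi(u)$ is the second derivative of the bounded function $\int\phi\rho_t$. Integrating against $(2c-|t|)_+$ gives
\[
 \int_{-c}^c\|\nabla(\chi_Ru)\|_{L^2}^2\,dt\leq C(\delta).
\]
Summing over the boundedly many $y\in Y$ completes the proof.
\end{proof}

\section{Parabolic limits}\label{s6}

In this section and the next, $u$ is a solution on $[0,T)$ with $T<\infty$, and $x_0$ is any atom of $\rho_T$. Its mass $m>0$ is not yet known to be at least $M_*$. Given $r_n\to0$, let
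\[
 u_n(t,x)=r_n^{d/2}u(T+r_n^2t,x_0+r_nx),\qquad\mu^n_t=|u_n(t)|^2dx,
\]
and let $\mu_0^n$ be the corresponding rescaling of $\rho_T$. Then $E(u_n)\to0$, and $\mu_0^n\to m\delta_0$ vaguely. We pass to subsequences without further mention.

\subsection{The limit equation}
By Corollaries~\ref{modulus} and~\ref{terminal} and the Arzel\`a--Ascoli theorem, $\mu_t^n\to\mu_t$ vaguely and locally uniformly on $(-\infty,0]$. The limit is vaguely continuous in $t$. Apply Corollary~\ref{modulus} from the time $0$, with $h=t$, $\psi=\chi(x/(A\sqrt{|t|}))$ and $2^k\sim A^2$. In the limit we get $|\int\psi\,d\mu_t-m|\lesssim A^{-2}\log A$. Hence
\begin{equation}\label{tail}
 \mu_t(\R^d)=m,\qquad\mu_t\bigl(|x|\geq A\sqrt{|t|}\bigr)\lesssim\frac{\log A}{A^2}\quad(A\geq2).
\end{equation}

Let $\Sigma_t$ be the finite set of atoms of $\mu_t$ with mass at least $M_*$, and let
\[
 \cU=\{(t,x):t<0,\ x\notin\Sigma_t\}.
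\]
This set is open, by the continuity of $\mu_t$. By \eqref{tail}, $\Sigma_t\subset B(0,A_0\sqrt{|t|})$ for a constant $A_0$.

\begin{lemma}\label{limit}
The sequence $\nabla u_n$ is bounded in $L^2_{\rm loc}(\cU)$, and $u_n\to v$ in $L^2_{\rm loc}(\cU)$. Locally in $\cU$ we have $v\in L^2_tH^1_x\cap C_tL^2_x$, $\mu_t=|v(t)|^2dx$, and
\begin{equation}\label{veq}
 iv_t+\Delta v=-Uv,\qquad U=K*\mu_t.
\end{equation}
If $e$ is the vague limit of $|\nabla u_n|^2dx\,dt$ on $\cU$, then for some $A_1\geq A_0$ and all $\tau>0$,
\begin{equation}\label{ext}
 e\bigl(\{\tau\leq|t|\leq2\tau,\ |x|>A_1\sqrt{|t|}\}\bigr)\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
Let $(t_0,z)\in\cU$. Choose $r,\delta>0$ with $\mu_{t_0}(\overline{B(z,2r)})<M_*-\delta$, and $\ell$ with $L\ell\leq r$ and $\ell^2<|t_0|$. For large $n$, Proposition~\ref{kinetic} applies to $u_n$ with $\Omega\supset B(z,r)$. This gives the local bound on $\nabla u_n$.

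For \eqref{ext}, take $\ell=\frac12\sqrt{|t_0|}$ and $\delta=M_*/2$. By \eqref{tail}, if $A$ is a large constant and $R<\infty$, then $\Omega$ contains $\{A\sqrt{|t_0|}<|x|<R\}$ for all large $n$. The bound in Proposition~\ref{kinetic} does not depend on $R$. Let $n\to\infty$ and then $R\to\infty$, and cover $[-2\tau,-\tau]$ by boundedly many of the resulting time intervals.

By \eqref{lor1}, $\partial_tu_n$ is locally bounded in $L^2_tH^{-1}_x$ on $\cU$. By the Aubin--Lions lemma, $u_n\to v$ locally in $L^2_tL^q_x$ for $q<2^*$. Writing $K$ as a continuous function vanishing at infinity plus a function small in $L^p$, we see that $K*\mu^n_t\to U(t)$ in $L^p_{\rm loc}$ for $p<d/2$, boundedly in $t$. Since $\frac2d+\frac1{2^*}<1$, we may pass to the limit in the equation. Finally, $v\in L^2_tH^1_x\cap H^1_tH^{-1}_x\subset C_tL^2_x$ locally. So the identity $\mu_t=|v(t)|^2dx$, valid for almost every $t$, holds for all $t$.
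\end{proof}

\subsection{Vanishing at large distances}

\begin{lemma}\label{far}
There is $A$ such that $v(t,x)=0$ for $|x|>5A(1+|t|)$.
\end{lemma}

\begin{proof}
Let $\lambda=1-t\geq2\sqrt{|t|}$, let $A\geq A_1$ be large, and write $\|\cdot\|_*$ for the norm of $L^2(|x|\geq A\lambda)$. By \eqref{tail}, and by \eqref{ext} summed over dyadic $\tau$,
\begin{equation}\label{decay}
 \mu_t\bigl(|x|\geq\tfrac12A\lambda\bigr)\lesssim\frac{\sqrt{|t|}}{A\lambda},\qquad
 \int_{-\infty}^0\frac{\|v\|_*}\lambda\,dt\lesssim A^{-1/2},\qquad
 \int_{-\infty}^0\frac{\|\nabla v\|_*}\lambda\,dt\lesssim1.
\end{equation}

\medskip\noindent\textbf{Step 1: the potential is small far away.}
Let $\zeta=1-\chi(x/(A\lambda))$ and $w=\zeta v$. On compact time intervals $w\in L^2_tH^1_x\subset\cX$, and
\[
 (i\partial_t+\Delta)w=-Uw+[i\partial_t+\Delta,\zeta]v.
\]
By \eqref{decay}, the norm of the commutator in $L^1_tL^2_x$ and the norm of $w$ in $L^\infty_tL^2_x$ are $O(A^{-1/2})$. On $\supp\zeta$, split $U$ according to whether the source lies in $\{|x|\geq A\lambda/2\}$. The first part is $O(A^{-1})$ in $L^\infty_tL_x^{d/2,\infty}$, and the second is at most $4m(A\lambda)^{-2}$. By \eqref{str} and \eqref{lor1},
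\[
 \|w\|_\cX\lesssim A^{-1/2}+A^{-1}\|w\|_\cX
\]
on each compact interval. Hence $\|w\|_{\cX((-\infty,0))}\lesssim A^{-1/2}$. For $|x|\geq4A\lambda$ we have $U\leq K*|w|^2+m(2A\lambda)^{-2}$. So by \eqref{lor2},
\begin{equation}\label{Usmall}
 \int_{-\infty}^0\|U(t)\|_{L^\infty(|x|\geq4A\lambda)}\,dt\lesssim A^{-1}.
\end{equation}
Fix $A$ so large that the left side is at most the constant $\eps_d$ of Lemma~\ref{kpv}.

\medskip\noindent\textbf{Step 2: conformal coordinates.}
Put
\[
 \tau=1/\lambda\in(0,1),\qquad y=x/\lambda,\qquad\tilde v(\tau,y)=\lambda^{d/2}e^{i|x|^2/(4\lambda)}v(t,x).
\]
Then $(i\partial_\tau+\Delta_y)\tilde v=-\lambda^2U\tilde v$ and $d\tau=\lambda^{-2}dt$. Let $\theta(y_1)$ be smooth, equal to $0$ for $y_1\leq4A$ and to $1$ for $y_1\geq5A$. The function $z=\theta\tilde v$ satisfies
\[
 (i\partial_\tau+\Delta_y)z=Wz+H,\qquad W=-\lambda^2U\mathbf 1_{\{y_1\geq4A\}},\qquad H=2\theta'\partial_{y_1}\tilde v+\theta''\tilde v.
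\]
By \eqref{Usmall}, $\|W\|_{L^1_\tau L^\infty_y}\leq\eps_d$. On the support of $H$ we have $4A\lambda\leq x_1\leq5A\lambda$, so
\[
 \|H\|_{L^2_y}\lesssim_A\lambda(\|\nabla v\|_*+\|v\|_*).
\]
Thus $H\in L^1_\tau L^2_y$ by \eqref{decay}. The first bound in \eqref{decay} also shows that $z(\tau)\to0$ in $L^2$ both as $\tau\to0$ and as $\tau\to1$. Lemma~\ref{kpv} now gives, for all $\gamma>0$,
\[
 \sup_\tau\|e^{\gamma y_1}z(\tau)\|_{L^2}\leq C_de^{5A\gamma}\|H\|_{L^1_\tau L^2_y}.
\]
Letting $\gamma\to\infty$, we find that $v=0$ for $x_1>5A\lambda$. The same argument applies in every direction.
\end{proof}

\subsection{Vanishing outside the convex hull}

\begin{lemma}\label{pot}
Locally in $\cU$, the potential $U$ belongs to $L^\infty_tL^d_x$.
\end{lemma}

\begin{proof}
Let $\zeta,\tilde\zeta\in C_c^\infty(\cU)$ take values in $[0,1]$, with $\tilde\zeta=1$ near $\supp\zeta$. Near $\supp\zeta$, the difference $U-K*|\tilde\zeta v|^2$ is bounded and uniformly Lipschitz in $x$. By \eqref{lor2} and the Hardy--Littlewood--Sobolev inequality,
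\[
 \|K*|f|^2\|_{L^\infty}+\|K*\nabla|f|^2\|_{L^d}\lesssim\|f\|_{H^1}^2.
\]
So $U$ agrees on $\supp\zeta$ with a function $W$ such that multiplication by $W(t)$ has norm at most $k(t)=C(1+\|\tilde\zeta v\|_{H^1}^2)$ on $L^2$ and on $H^1$. Here $k\in L^1_t$. By interpolation the same bound holds on $H^{1/2}$. It therefore holds, up to a constant independent of $\eps$, for the norm
\[
 \|f\|_\eps=\|\min(\langle\xi\rangle,\eps^{-1})^{1/2}\hat f\|_{L^2}
 \sim\inf_{f=f_1+f_2}\bigl(\|f_1\|_{H^{1/2}}+\eps^{-1/2}\|f_2\|_{L^2}\bigr).
\]

The function $w=\zeta v$ solves $(i\partial_t+\Delta)w=G-Ww$, where $G=[i\partial_t+\Delta,\zeta]v\in L^2_{t,x}$. Hence
\[
 \frac d{dt}\|w\|_\eps^2\lesssim\|G\|_{L^2}\|w\|_{H^1}+k(t)\|w\|_\eps^2.
\]
Gronwall's inequality and the limit $\eps\to0$ give $\zeta v\in L^\infty_tH^{1/2}_x$. Then $|\zeta v|^2\in L^\infty_tL_x^{d/(d-1)}$, and so $K*|\zeta v|^2\in L^\infty_tL^d_x$. As $\zeta$ was arbitrary, the lemma follows.
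\end{proof}

\begin{proposition}\label{hull}
For every $t_0<0$, the set $\Sigma_{t_0}$ is nonempty and $\mu_{t_0}$ is supported in its convex hull. In particular $m\geq M_*$.
\end{proposition}

\begin{proof}
Let $B(p,R)$ be any ball containing $\Sigma_{t_0}$. We show that $v(t_0)=0$ outside this ball. Choose $0<R'<R$ and $0<\eps<|t_0|$ such that $\Sigma_t\subset B(p,R')$ for $|t-t_0|\leq\eps$. Let $w=\zeta_1(t)\zeta_2(x)v$, where $\zeta_1$ is supported in $|t-t_0|<\eps$ and equals $1$ for $|t-t_0|\leq\eps/2$, while $\zeta_2$ vanishes on $B(p,R')$ and equals $1$ outside $B(p,R)$. By Lemma~\ref{far}, $w$ has compact support in $\cU$. Moreover
\[
 (i\partial_t+\Delta)w=-Uw+G,
\]
where $G\in L^2_{t,x}$ has compact support in $\{|x-p|\leq R\}\cup\{|t-t_0|\geq\eps/2\}$. Choose $D$ so large that
\[
 \varphi=|x-p|^2-D(t-t_0)^2\leq R^2\quad\text{on }\supp G.
\]

For $\kappa>0$ we have $e^{\kappa\varphi}(i\partial_t+\Delta)e^{-\kappa\varphi}=\mathcal S+\mathcal A$, where
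\[
 \mathcal S=i\partial_t+\Delta+\kappa^2|\nabla\varphi|^2,\qquad
 \mathcal A=-2\kappa\nabla\varphi\cdot\nabla-\kappa\Delta\varphi-i\kappa\varphi_t
\]
are symmetric and antisymmetric, respectively. A direct computation gives
\[
 [\mathcal S,\mathcal A]=-8\kappa\Delta+32\kappa^3|x-p|^2-2\kappa D.
\]
Let $f=e^{\kappa\varphi}w$. Since $\|(\mathcal S+\mathcal A)f\|^2\geq\langle[\mathcal S,\mathcal A]f,f\rangle$ and $|x-p|\geq R'$ on $\supp w$, we get for large $\kappa$
\[
 8\kappa\|\nabla f\|_{L^2_{t,x}}^2+\|f\|_{L^2_{t,x}}^2\leq\|e^{\kappa\varphi}(i\partial_t+\Delta)w\|_{L^2_{t,x}}^2 .
\]
The computation is justified by mollifying $w$, because $w\in L^2_tH^1_x$ and, by Lemma~\ref{pot}, $Uw\in L^2_{t,x}$. The same lemma and Sobolev's inequality give $\|Uf\|_{L^2_{t,x}}\leq C(w)\|\nabla f\|_{L^2_{t,x}}$. This term is absorbed for large $\kappa$, which leaves
\[
 \|e^{\kappa\varphi}w\|_{L^2_{t,x}}\leq2e^{\kappa R^2}\|G\|_{L^2_{t,x}}.
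\]
Letting $\kappa\to\infty$, we see that $w=0$ where $\varphi>R^2$. By continuity in time, $v(t_0)=0$ outside $B(p,R)$.

If $\Sigma_{t_0}$ were empty, two disjoint balls would give $\mu_{t_0}=0$, contrary to \eqref{tail}. The convex hull of a nonempty finite set is the intersection of the balls containing it, so the proof is complete.
\end{proof}

\section{Motion of the point masses}\label{s7}

Assume in this section that $v\equiv0$. Then $u_n\to0$ locally in $L^\infty_tL^2_x$ on $\cU$, while $\nabla u_n$ is locally bounded in $L^2_{t,x}$.

By the continuity of $\mu_t$, every ball about a point of $\Sigma_{t_0}$ meets $\Sigma_t$ for $t$ near $t_0$. So $N(t)=\#\Sigma_t$ is lower semicontinuous. Being bounded and integer valued, it is locally constant on an open dense set. On an interval $J$ where $N$ is constant, the atoms lie on continuous disjoint paths $y_1,\dots,y_N$. Their masses $m_j$ are constant, as one sees from the first identity in \eqref{vir} with $a$ a cutoff equal to $1$ near one atom.

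\begin{proposition}\label{motion}
Equation \eqref{newton} holds on any open interval $J$ on which $N$ is constant.
\end{proposition}

\begin{proof}
Define distributions on $J$ by
\[
 G_j=m_j\ddot y_j+4\sum_{k\neq j}m_jm_k\frac{y_j-y_k}{|y_j-y_k|^4}.
\]
Let $\Pi$ be the vague limit on $\cU$ of $4\Re(\nabla u_n\otimes\nabla\bar u_n)\,dx\,dt$. It is a measure with values in nonnegative symmetric matrices, and its trace is $4e$.

\medskip\noindent\textbf{Step 1: the momentum equation.}
Fix $t_0\in J$ and $p=(p_1,\dots,p_N)\in(\R^d)^N$. Let $\eps$ be less than one tenth of the distance between any two of the $y_j(t_0)$. Let $J'\Subset J$ be a neighborhood of $t_0$ on which $|y_j(t)-y_j(t_0)|<\eps$. Take $X\in C_c^\infty(\R^d;\R^d)$ equal to $p_j$ on $B(y_j(t_0),2\eps)$ for each $j$. We claim that
\begin{equation}\label{stress}
 \sum_jp_j\cdot G_j=\int_{\R^d}\nabla X:d\Pi\qquad\text{in }\mathcal D'(J').
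\end{equation}

Choose $a\in C_c^\infty$ equal to $p_j\cdot x$ on the same balls. Then $X-\nabla a$ is supported away from the atoms, so \eqref{vir} gives
\[
 2\Im\int\bar u_nX\cdot\nabla u_n=\frac d{dt}\int a\,d\mu^n_t+o(1)\longrightarrow\sum_jm_jp_j\cdot\dot y_j
\]
in distributions. Hence $\cQ_X(u_n)\to\sum_jm_jp_j\cdot\ddot y_j$.

In $\cQ_X(u_n)$, the first term tends to the right side of \eqref{stress}, and the second tends to zero. In the third, split the kernel continuously into parts supported in $|x-x'|<\eps/2$ and in $|x-x'|>\eps/4$. The near part involves only points in a fixed compact set which avoids the atoms. By \eqref{lor2} it is $O(\|\zeta u_n\|_{L^2}^2\|\nabla(\zeta u_n)\|_{L^2}^2)$ for a suitable cutoff $\zeta$, and so it tends to zero in $L^1(J')$. The far part has a continuous kernel vanishing at infinity. Its limit is
\[
 -2\sum_{j\neq k}m_jm_k\frac{(p_j-p_k)\cdot(y_j-y_k)}{|y_j-y_k|^4}.
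\]
This proves \eqref{stress}. In particular $G=(G_1,\dots,G_N)$ is a Radon measure.

By \eqref{ext}, $e(J'\times\{|x|\geq R\})\to0$ as $R\to\infty$. Applying \eqref{stress} to $\chi(\cdot/R)X$, we may therefore replace compact support of $X$ by boundedness of $\nabla X$.

\medskip\noindent\textbf{Step 2: monotone test fields.}
Suppose that
\begin{equation}\label{mono}
 (p_j-p_k)\cdot(y_j(t_0)-y_k(t_0))>0\qquad\text{for all }j\neq k.
\end{equation}
Let $X_0=p_j$ on $B(y_j(t_0),3\eps)$. For small $\eps,\theta>0$ we have
\[
 (X_0(x)-X_0(x'))\cdot(x-x')\geq\theta|X_0(x)-X_0(x')|^2
\]
on the union of these balls. Equivalently, $2\theta X_0-\mathrm{Id}$ is $1$-Lipschitz there. By Kirszbraun's theorem it has a $1$-Lipschitz extension $\Phi$ to $\R^d$. Then $(\Phi+\mathrm{Id})/(2\theta)$ is a monotone Lipschitz extension of $X_0$; this device is due to Minty \cite{Minty}. Mollifying at scale $\eps$ gives a field $X$ allowed in \eqref{stress}, with $\nabla X+\nabla X^{T}\geq0$. Thus $p\cdot G\geq0$ near $t_0$.

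Write $G=g|G|$ with $|g|=1$. Using rational $p$, we find that for $|G|$-almost every $t_0$ the inequality $p\cdot g(t_0)\geq0$ holds on the cone \eqref{mono}. This open cone contains $p=y(t_0)$, so its closure is described by the corresponding non-strict inequalities. Farkas' lemma gives $s_{jk}=s_{kj}\geq0$ with
\[
 g_j=\sum_{k\neq j}s_{jk}(y_j-y_k).
\]
The choice of least Euclidean norm is measurable in time. It is locally bounded, because $\sum_{j<k}s_{jk}|y_j-y_k|^2=g\cdot y$. Now set $\sigma_{jk}=s_{jk}|G|$.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{s8}

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $S$ be the set of atoms of $\rho_T$, with masses $m(x_0)$. By Proposition~\ref{hull}, each has mass at least $M_*$, so $S$ is finite.

Fix $r>0$ and let $F_r=\{\dist(x,S)\geq r\}$. The finite measure $\rho_T$ has no atoms off $S$. So for each $\eta>0$, Corollary~\ref{terminal} gives $\ell>0$ and $t_1<T$ such that
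\begin{equation}\label{unif}
 \rho_t(B(x,\ell))\leq\eta\qquad\text{for }x\in F_r,\ t_1\leq t<T.
\end{equation}
If $S$ were empty, this would hold for all $x$. For small $\eta$, Lemma~\ref{small} at scale $\ell$, together with \eqref{lor1} and \eqref{lor2}, would give $\int V|u|^2\leq\|\nabla u\|_{L^2}^2+C(\ell)$. Conservation of energy would then bound $\|\nabla u\|_{L^2}$, contradicting blowup. Hence $S\neq\emptyset$.

Take $\eta=\min(\eta_0,M_*/4)$. Apply Proposition~\ref{kinetic} with $\delta=M_*/2$, at times $t_0$ close to $T$ and at the scale $\frac12\sqrt{T-t_0}$. By \eqref{unif}, $F_r\subset\Omega$, and so
\[
 \int_{T-2\tau}^{T-\tau}\int_{F_r}|\nabla u|^2\,dx\,dt\lesssim1\qquad\text{for all small }\tau.
\]
By the Cauchy--Schwarz inequality and summation over dyadic $\tau$, $\nabla u\in L^1_tL^2_x([0,T)\times F_r)$.

Let $\zeta$ be a cutoff supported in $F_r$ and equal to $1$ on $F_{2r}$. Then $[\Delta,\zeta]u\in L^1_tL^2_x$, and Lemma~\ref{locstr} at scale $\ell$ shows that $\zeta u\in\cX$ up to time $T$. By \eqref{lor1}, $(i\partial_t+\Delta)(\zeta u)\in\cX'+L^1_tL^2_x$. Duhamel's formula and \eqref{str} now show that $\zeta u(t)$ converges in $L^2$ as $t\to T$. As $r$ was arbitrary, there is $u^*\in L^2$ with $u(t)\to u^*$ in every $L^2(F_r)$. Together with Corollary~\ref{terminal}, this proves (1).

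By \eqref{tail} at time $-1$, applied to every sequence $r_n=\sqrt{T-t_n}\to0$,
\begin{equation}\label{window}
 \liminf_{t\to T}\rho_t\bigl(B(x_0,A\sqrt{T-t})\bigr)\geq m(x_0)-CA^{-2}\log A.
\end{equation}
Let $\Omega_t=\{\dist(x,S)\geq A\sqrt{T-t}\}$. Since $M(u)=M(u^*)+\sum m(x_0)$, \eqref{window} gives
\[
 \limsup_{t\to T}\|u(t)\|_{L^2(\Omega_t)}^2\leq M(u^*)+CA^{-2}\log A.
\]
Also $\mathbf 1_{\Omega_t}u(t)\rightharpoonup u^*$ in $L^2$. Expanding the square proves (2).

Finally, suppose that $(T-t_n)\|\nabla u(t_n)\|_{L^2}^2$ is bounded for some $t_n\to T$. With $r_n=\sqrt{T-t_n}$, the sequence $u_n(-1)$ is bounded in $H^1$. Then $\mu_{-1}$ has no atoms, contrary to Proposition~\ref{hull}. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
The existence of limits and the decomposition in (1) follow from \eqref{tail}, Lemma~\ref{limit} and Proposition~\ref{hull}. If $v(t)\neq0$, the convex hull of the atoms has positive measure. Then $N(t)\geq d+1$, and so $m>(d+1)M_*$. Part (2) was proved in Section~\ref{s7}.

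If $m<2M_*$, then $v\equiv0$ and $N\equiv1$. Proposition~\ref{motion} gives $\ddot y_1=0$ on $(-\infty,0)$. Since $|y_1(t)|\leq A_0\sqrt{|t|}$, it follows that $y_1\equiv0$. Thus every limit equals $m\delta_0$, and evaluating at time $-1$ gives the last formula in (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{global}]
Since $xu\in C([0,\infty);L^2)$, the pseudo-conformal transformation
\[
 u(t,x)=t^{-d/2}e^{i|x|^2/(4t)}\,\tilde u(-1/t,x/t)
\]
defines an $H^1$ solution $\tilde u$ on $[-1,0)$. If $\tilde u$ extends to time $0$, let $S=\emptyset$ and $u^*=\tilde u(0)$. Otherwise take $S$, $m$ and $u^*$ from Theorem~\ref{main1}. By the asymptotics of the free flow, there is $u_+\in L^2$ with $M(u_+)=M(u^*)$ and
\[
 e^{it\Delta}u_+=t^{-d/2}e^{i|x|^2/(4t)}u^*(x/t)+o_{L^2}(1).
\]
The condition $|x/t-\xi|<A\sqrt{1/t}$ is the same as $|x-t\xi|<A\sqrt t$. So the corollary follows from parts (1) and (2) of Theorem~\ref{main1} and from \eqref{window}.
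\end{proof}

\end{document}
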